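\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\co}{\mathcal{O}}

\begin{document}

\title[An inaccessible graph]{An Inaccessible Graph and a Graph of Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unimodular, inaccessible, vertex transitive graph is constructed, together with a vertex transitive quotient of intermediate growth. Neither graph is quasi-isometric to a Cayley graph, or even a quasi-retract of one.
\end{abstract}

\maketitle

\section{Introduction}

Graphs other than Bass--Serre trees will be connected and locally finite. Two rays determine the same {\it end} if no finite set of vertices separates their tails. An end is {\it thick} if it contains infinitely many disjoint rays. Following Thomassen and Woess \cite{TW}, we call a graph {\it accessible} if, for some $k$, any two ends can be separated by at most $k$ vertices. An end is {\it special} if there is no $k$ such that it can be separated from each other end by at most $k$ vertices. A graph with a special end is therefore inaccessible.

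Write $B(r)$ for a ball of radius $r$ in a vertex transitive graph. The growth of the graph is {\it subexponential} if $|B(r)|^{1/r}\to 1$, and {\it intermediate} if in addition $|B(r)|$ has no polynomial bound. The graph is {\it unimodular} if some transitive group $G$ of automorphisms has $|G_uv|=|G_vu|$ for all vertices $u,v$.

A graph $Z$ is an {\it $L$-retract} of a graph $Z'$ if there are $L$-Lipschitz maps $\mu:VZ\to VZ'$ and $\mu':VZ'\to VZ$ such that $\mu'\mu$ moves each vertex a distance at most $L$. It is a {\it quasi-retract} of $Z'$ if this holds for some $L$ (see \cite{Al}). Quasi-isometric graphs are quasi-retracts of each other.

The question whether each vertex transitive graph is quasi-isometric to a Cayley graph is due to Woess \cite{W}. For graphs of polynomial growth the answer is yes, by Trofimov's theorem \cite{Tr}. Eskin, Fisher and Whyte \cite{EFW} proved that the graphs $DL(m,n)$, $2\le m<n$, of Diestel and Leader \cite{DL} are counterexamples. These are still retracts of the Cayley graphs $DL(n,n)$. Dunwoody \cite{D2} gave an inaccessible counterexample, in which every thick end is special. All these graphs have exponential growth and come from non-unimodular actions. Hamann \cite{H} showed that an accessible counterexample always has a one-ended factor which is itself quasi-isometric to no Cayley graph.

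We strengthen Dunwoody's theorem as follows.

\begin{theorem}
There is a covering $X\to Y$ of vertex transitive graphs with the following properties.
\begin{enumerate}
\item[(i)] Neither $X$ nor $Y$ is a quasi-retract of a Cayley graph.
\item[(ii)] $X$ is unimodular and inaccessible, and each of its thick ends is special.
\item[(iii)] $Y$ has intermediate growth, and in $Y$ we have $|B(r)|\le\exp(r^{0.77})$ for infinitely many $r$.
\end{enumerate}
\end{theorem}

So the positive answer for polynomial growth does not extend to subexponential growth. We know of no earlier example that shows this. One can say exactly in which degrees it fails.

\begin{corollary}
There is a vertex transitive graph of degree $d$ and subexponential growth which is not quasi-isometric to a Cayley graph if and only if $d\ge4$.
\end{corollary}

The argument of \cite{D2} rests on the absence of a one-ended subgraph carrying a special end. It does not apply to $X$, which has a special end carried by a one-ended Cayley graph. Our obstruction is different. Suppose that a cycle in a Cayley graph can be contracted using short cycles. How far one has to travel to do so is bounded in terms of the degree and the length of the cycle, because there are only finitely many presentations of a given size. In a vertex transitive graph there is no such bound. A short cycle may give a relation which holds only modulo a vertex stabilizer, and the error may become visible only at an enormous distance.

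The idea of hiding a central extension by $\Z/2$ in the vertex stabilizers comes from de la Salle and Tessera \cite{ST}. They used it to obtain uncountably many large-scale simply connected vertex transitive graphs, all quasi-isometric to one Cayley graph. Here a pair of counters makes the hidden extension visible to quasi-isometries. To keep the growth small we place finite groups sparsely along an orbit of the Grigorchuk group, which is the method of Bartholdi and Erschler \cite{BE1,BE2}. The graph $X$ is then obtained from an infinite chain of amalgams, on the pattern of Dunwoody's inaccessible group \cite{D1}.

The parameters of the construction are not given effectively. We do not know whether $|B(r)|\le\exp(r^\nu)$ can be achieved for some $\nu<1$ and all large $r$.

\section{The graphs}

Let $\Gamma$ be the first Grigorchuk group, generated by its four standard involutions and acting on the right on $\{0,1\}^\N$. Let $\co$ be the orbit of $\rho=111\dots$, with the metric of its Schreier graph. We use the following standard facts (see \cite{G1,G2}). The group $\Gamma$ is an infinite $2$-group, so it is one-ended, and its growth is superpolynomial. The orbit $\co$ is dense. Every cylinder supports a non-trivial element of $\Gamma$, and hence an involution. The subgroup $\Gamma^0$ of elements fixing a neighbourhood of $\rho$ pointwise has index $4$ in the stabilizer of $\rho$.

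If $\gamma_0,\dots,\gamma_r\in\Gamma$ are the values of the prefixes of a word, then $\{\rho\gamma_0^{-1},\dots,\rho\gamma_r^{-1}\}$ is called its {\it inverted orbit}. By \cite{Ba} and \cite[\S4]{BE1} there are constants $c$ and $\nu<0.77$ such that, for $r\ge1$,
\begin{equation}\label{inv}
\parbox{0.85\textwidth}{the words of length at most $r$ represent at most $\exp(cr^\nu)$ elements, and have at most $\exp(cr^\nu)$ different inverted orbits, each with at most $cr^\nu$ points.}
\end{equation}

Every cylinder $C$ supports finite subgroups with arbitrarily large orbits in $\co\cap C$. For an involution $g$ supported on $C$ moves some smaller cylinder $C'$ off itself. If a finite group $Q$ is supported on $C'$, then $\langle Q,g\rangle\cong Q\wr\Z/2$ is finite, and the orbits of points of $C'$ have doubled in size. Now use induction.

The construction depends on a function $R(n,\ell)\ge\ell$, which is arbitrary until the last part of the proof. We choose data at {\it levels} $n=1,2,\dots$ in turn, starting with $r_0=1$. At level $n$ take a cylinder $C_n=1^m0\{0,1\}^\N$, with $m$ larger than at earlier levels, such that
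\begin{enumerate}
\item[(a)] each element of $\Gamma^0$ of length at most $2r_{n-1}$ fixes $C_n$ pointwise.
\end{enumerate}
Next take a finite subgroup $Q_n$ supported on $C_n$, with an orbit $O_n\subset\co\cap C_n$ large enough to contain points $x_{n,1},\dots,x_{n,8}$ such that
\begin{enumerate}
\item[(b)] each $x_{n,i}$ is at distance more than $r_{n-1}$ from the other seven, from $\rho$, and from the points $x_{m,i'}$ with $m<n$.
\end{enumerate}
Finally choose integers $p_n\ge2$, $j_n$ and $r_n>r_{n-1}$, in this order. Each is to be large in terms of everything chosen before it, the precise requirements being \eqref{choice} and \eqref{radius} below. Put $q_n=p_n+1$.

Let $D(m)$ be the dihedral group of order $2m$, generated by involutions $\iota_1,\iota_2$. The element $\kappa_n=(\iota_1\iota_2)^{j_n}$ of $D(2j_n)$ is a central involution, of word length $2j_n$. A {\it state} consists of
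\[x\in\co,\qquad w\in\{0,1,2\},\qquad e,e'\in\Z/2,\]
and, for every level $n$,
\[\alpha_n,\beta_n\in D(2j_n),\quad \xi_n:D(2j_n)\to\Z/2,\quad u_n\in D(p_n),\quad v_n\in D(q_n).\]
One may think of $\xi_n$ as a circular tape, written on at $\alpha_n$ and read at $\kappa_n\beta_n$, and of $u_n,v_n$ as counters. The {\it position} of the state is $(x,w,(\alpha_n^{-1}\beta_n)_{n\ge1})$. The {\it base position over $x$} is $(x,1,(1,1,\dots))$.

Permutations of the set of states will act on the right. Each function $\theta$ from positions to $\Z/2$ gives a {\it flip}, which adds to $e$ the value of $\theta$ at the position. The flips form an elementary abelian group $U$. Let $z$ be the flip supported on the base position over $\rho$.

At level $n$ there are eight operations of order two.
\begin{itemize}
\item $\phi_{n,1},\phi_{n,2}$ multiply $\alpha_n$ on the right by $\iota_1,\iota_2$ respectively.
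\item $\phi_{n,3},\phi_{n,4}$ do the same to $\beta_n$.
\item $\phi_{n,5}$ adds $1$ to $\xi_n(\alpha_n)$.
\item $\phi_{n,6}$ adds $\xi_n(\kappa_n\beta_n)$ to $e$.
\item $\phi_{n,7},\phi_{n,8}$ do nothing if $e'=1$. If $e'=0$ they multiply $v_n$ on the right by $\iota_1,\iota_2$ respectively, and they do the same to $u_n$ provided that $\xi_n(\kappa_n\beta_n)=0$.
\end{itemize}
Let $S$ be the following set of fifteen involutions of the set of states.
\begin{itemize}
\item The four generators of $\Gamma$, acting on $x$.
\item $\tau_1,\tau_2$, which apply the transpositions $(0\,1),(1\,2)$ to $w$ when $x=\rho$.
\item $f_1,\dots,f_8$, where $f_i$ applies $\phi_{n,i}$ when $w\ne0$ and $x=x_{n,i}$ for some $n$.
\item $s$, which exchanges $e$ and $e'$ at the base position over $\rho$.
\end{itemize}
States not mentioned in a definition are fixed. Put $G=\langle U,S\rangle$.

Each element of $S$ other than $s$ induces a permutation of the positions and commutes with the map $e\mapsto e+1$. It therefore normalizes $U$. The element $s$ centralizes the flips that vanish at the base position over $\rho$, while $szs$ changes $e'$. Hence $U\cap sUs$ has index two in $U$, and $UsU=sU\cup zsU$.

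Let $Y$ be the graph with vertices $gU$ and edges $\{gU,gtU\}$, where $g\in G$ and $t\in S$. It is connected and $G$ acts transitively on its vertices. The neighbours of $gU$ are the sixteen distinct cosets $gtU$ with $t\in S'=S\cup\{zs\}$.

\medskip
To define $X$ we need some subgroups of $G$. For $x=\rho h$, $h\in\Gamma$, put $E_x=h^{-1}\langle s,\tau_1,\tau_2\rangle h$. This depends only on $x$. Let $f_{i,n}$ be defined like $f_i$, but with the operations at levels less than $n$ omitted. Put
\begin{align*}
H&=\langle U,\Gamma,s,\tau_1,\tau_2\rangle,&
H_n&=\langle U,\ Q_1,\dots,Q_n,\ E_x\ (x\in O_1\cup\dots\cup O_n)\rangle,\\
G_n&=\langle H_n,f_{1,n},\dots,f_{8,n}\rangle,&
K_n&=\langle H_n,f_{1,n+1},\dots,f_{8,n+1}\rangle.
\end{align*}
If $\tau\in E_{x_{n,i}}$ permutes the three values of $w$ cyclically and does nothing else, then
\begin{equation}\label{tail}
f_{i,n+1}=f_{i,n}\,(\tau^{-1}f_{i,n}\tau)\,(\tau^{-2}f_{i,n}\tau^2).
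\end{equation}
Indeed, at $x_{n,i}$ the right side applies $\phi_{n,i}$ twice, whatever $w$ is, and elsewhere it acts as $f_{i,n}^3$. Thus $K_n\le G_n\cap G_{n+1}$ and $G_{n+1}=\langle K_n,H_{n+1}\rangle$. Also $f_{1,n}\notin K_n$, since $K_n$ never changes $\alpha_n$.

The index of $U$ in $G_n$ is finite. To see this, let $\Pi$ be the set of positions with $x\in O_1\cup\dots\cup O_n$ and $\alpha_m=\beta_m$ for all $m>n$. It is finite and $G_n$-invariant, and the flips vanishing on $\Pi$ form a normal subgroup $U'$ of $G_n$. So $G_n=U'G_n'$, where $G_n'$ is generated by the flips supported on $\Pi$ and the listed $Q_m$, $E_x$ and $f_{i,n}$. On the states with $x\in O_1\cup\dots\cup O_n$, the group $G_n'$ changes only $x,w,e,e'$ and the coordinates of level at most $n$. Its action there depends on the other coordinates only through whether $\alpha_m=\beta_m$ for all $m>n$. On the remaining states it acts through a quotient of $Q_1\times\dots\times Q_n\times(\Z/2)^8$. Hence $G_n'$ is finite.

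In the tree product $P=G_1*_{K_1}G_2*_{K_2}\cdots$ the subgroups $H_n$ form an increasing chain. Its union is a copy of the subgroup $H_\infty=\bigcup H_n$ of $H$. Put
\[J=P*_{H_\infty}H.\]
Regard $S$ as a subset of $J$, with $f_i\in G_1$ and the other elements in $H$. Then $J=\langle U,S\rangle$. The statements about how elements of $S$ conjugate $U$ remain true in $J$, since each takes place in $G_1$ or in $H$. Let $X$ be the graph with vertices $gU$ and edges $\{gU,gtU\}$, where now $g\in J$. It is connected and vertex transitive, of degree $16$, and the natural homomorphism $J\to G$ induces a covering $X\to Y$.

For a vertex $v$, the map $g\mapsto|J_v(gv)|/|J_{gv}v|$ is a homomorphism from $J$ to the positive rationals (the modular function, see \cite{W}). It is trivial because $J$ is generated by involutions. So $X$ is unimodular.

\medskip
We turn to the cycles of these graphs. For $k\ge2$, call a closed path {\it $k$-contractible} in a subgraph if it becomes null-homotopic when a disc is attached along each closed path of length at most $k$ in that subgraph. Equivalently, it can be reduced to a trivial path, within the subgraph, by inserting and deleting closed subpaths of length at most $k$. We prove the following.
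\begin{equation}\label{cycle}
\parbox{0.85\textwidth}{\it For each $n$ there are integers $4\le k\le\ell$ and a $k$-contractible closed path in $X$, based at $U$ and of length at most $\ell$, whose image in $Y$ is not $n^2k$-contractible in the ball of radius $R(n,\ell)$ about $U$.}
\end{equation}

Fix $n$, and drop it from the notation $p,q,j,\kappa,\alpha,\beta,\xi,u,v$. Put $x_*=x_{n,1}$. Choose $g_i\in Q_n$ with $x_{n,i}g_i=x_*$, and $h\in\Gamma$ with $\rho h=x_*$. Define elements of $G_n$ by
\[F_i=g_i^{-1}f_{i,n}g_i,\qquad s_*=h^{-1}sh,\qquad y=s_*F_7F_8s_*.\]
By \eqref{tail}, the $F_i$ and $y$ are represented in $J$ by words in $S$ which depend only on the points and subgroups of $\Gamma$ chosen at levels up to $n$. Fix these words and let $\lambda$ bound their lengths. Thus $\lambda$ is known before $p$ is chosen. Put $k=(2p+4)\lambda$ and $\ell=2pq\lambda$, so that $4\le k\le\ell$. Our requirements on $p$ and then on $j$ are
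\begin{equation}\label{choice}
2pq>n^2k,\qquad j>R(n,\ell).
\end{equation}
The first can be met because $2pq$ is quadratic in $p$ and $k$ is linear.

The following relations hold in $G_n$, and so in $J$.
\begin{enumerate}
\item[(R1)] $F_1,F_2,F_5$ commute with $F_3,F_4$, and $F_1,F_2$ commute with $F_6$.
\item[(R2)] $[F_5,F_6]\in U$, and $F_1,F_2$ normalize $U$.
\item[(R3)] $y^p$ commutes with $F_1F_3$, $F_2F_4$ and $F_5$, and $y^q$ commutes with $F_6$.
\end{enumerate}
The normalizing was explained above. For the rest, note that all the elements involved preserve $x$ and $w$. If $x\ne x_*$ or $w=0$, then $s_*$ acts trivially and at most one $F_i$ acts non-trivially, so all the commutators act trivially. If $x=x_*$ and $w\ne0$, then $F_i$ acts as $\phi_{n,i}$. This gives (R1). It also shows that $[F_5,F_6]$ is the flip supported on the positions with $x=x_*$, $w\ne0$ and $\alpha^{-1}\beta=\kappa$.

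For (R3), still with $x=x_*$ and $w\neq0$, let the {\it active bit} be $e$ at the base position over $x_*$, and $e'$ at other positions. If the active bit is $1$, then $y$ does nothing. If it is $0$, then $y$ multiplies $v$ by $\iota_1\iota_2$, and does the same to $u$ when $\xi(\kappa\beta)=0$. So $y^p$ changes only $v$, in a way that depends only on the active bit. The elements $F_1F_3$, $F_2F_4$ and $F_5$ do not involve $v$. They preserve $e$, $e'$ and the property of being at the base position, so they commute with $y^p$. Finally, $y^q$ and $F_6$ both preserve $\xi(\kappa\beta)$. The first is trivial where this is $1$, and the second where it is $0$. So they commute.

Let $\tilde J$ be the group with generating set $S\cup U$ whose relators are all the words of length at most $k$ that are trivial in $J$. Then (R1)--(R3) hold in $\tilde J$, for our fixed words. Put $A=(F_1F_2)^j$ and $A'=(F_1F_3F_2F_4)^j$. By (R1) we have $A'=A(F_3F_4)^j$ in $\tilde J$, and
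\[[A'F_5A'^{-1},F_6]=[AF_5A^{-1},F_6]=A[F_5,F_6]A^{-1}.\]
By (R2) this equals, in $\tilde J$, a single letter $\zeta\in U$. By (R3), $y^{pq}$ commutes with $A'$, $F_5$ and $F_6$, and hence with $\zeta$. So the word
\[W=y^{pq}\,\zeta\,y^{-pq}\,\zeta\]
is trivial in $\tilde J$. A word in $S\cup U$ traces a path in $X$ through the cosets of its prefixes, letters of $U$ causing no movement. Inserting or deleting a relator of $\tilde J$ inserts or deletes a closed subpath of length at most $k$, and leaves the rest of the path alone. Thus $W$ traces a $k$-contractible closed path, of length at most $\ell$.

When $x=x_*$ and $w\ne0$, the element $A$ multiplies $\alpha$ by $\kappa$. So $\zeta$ is the flip supported where $x=x_*$, $w\ne0$ and $\alpha=\beta$. In particular it changes $e$ at the base position over $x_*$.

Let $\sigma$ be the state with $x=x_*$, $w=1$ and all other coordinates trivial. For a vertex $gU$ of $Y$, let $\psi(gU)$ be the pair $(u,v)$ in the state $\sigma g$. This is well defined, as flips do not alter the counters. Suppose that $gU$ lies in the ball $B$ of radius $R=R(n,\ell)$ about $U$. Then $g$ is a product of flips and at most $R$ elements of $S$. So in $\sigma g$ both $\beta$ and all points in the support of $\xi$ have word length at most $R$. Since $\kappa\beta$ has length at least $2j-R>R$, we have $\xi(\kappa\beta)=0$.

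It follows that along an edge of $B$ the pair $(u,v)$ is either unchanged or multiplied by $(\iota_1,\iota_1)$ or $(\iota_2,\iota_2)$. As $p$ and $q$ are coprime, these two involutions generate a dihedral group whose Cayley graph is a cycle of length $2pq$. Thus $\psi$ maps $B$ to this cycle, sending each edge to an edge or a vertex.

Now follow $\sigma$ along $W$, whose path lies in $B$. At first the active bit is $e=0$, and each of the $pq$ factors $y$ advances $\psi$ by two steps. Then $\zeta$ makes the active bit $1$, and each factor $y^{-1}$ fixes the state. Each factor has length at most $\lambda<2pq-2$, so none of them can make an extra circuit of the cycle. The path of $W$ therefore has winding number one. By \eqref{choice}, a closed path in $B$ of length at most $n^2k$ has winding number zero. This proves \eqref{cycle}.

\medskip
Next we estimate the growth of $Y$. We show that there is a constant $c_n$, depending only on the choices made before $r_n$, such that
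\begin{equation}\label{growth}
|B(r)|\le\exp(c_nr^\nu)\qquad(1\le r\le r_n).
\end{equation}
It is enough to count the elements $g=t_1\cdots t_r$ with $t_l\in S'\cup\{1\}$. Let $\gamma_l$ be the product of the letters from $\Gamma$ among $t_1,\dots,t_l$. Then $g$ sends the coordinate $x$ to $x\gamma_r$, and applies a permutation $g_x$ to the other coordinates. Here $g_x$ is the product, over the letters $t_l$ not in $\Gamma$, of the operations performed by $t_l$ at the point $x\gamma_l$.

Call $\rho$ and the points $x_{m,i}$ with $m\le n$ {\it old}, and those with $m>n$ {\it new}. Operations are performed only at old and new points. Let $g_x'$ be the product of those performed at old points, and $g_x''$ the product of those at new points. The points $x\gamma_l$ are within distance $r$ of each other. So by (b), if a new point is among them, then no other old or new point is. Hence $g_x=g_x'g_x''$, and $g$ is determined by $\gamma_r$ and the two functions $g',g''$. By \eqref{inv} there are at most $\exp(cr^\nu)$ choices for $\gamma_r$.

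The operations at old points change only $w,e,e'$ and the coordinates of level at most $n$. They depend on the other coordinates only through whether $\alpha_m=\beta_m$ for all $m>n$. So they generate a finite group, whose order is bounded in terms of the first $n$ levels. The function $g'$ takes values in this group. It is supported on the points $\rho h\gamma_l^{-1}$, where $h$ runs through a fixed finite set with $\rho h$ old. Take the word for $\gamma_r$, and insert $h^{-1}h$ after each prefix, for each such $h$. The inverted orbit of the resulting word contains all these points, and its length is at most a constant multiple of $r$. By \eqref{inv} there are at most $\exp(c_n'r^\nu)$ choices for $g'$, where $c_n'$ depends only on the choices made before $r_n$.

The operations at new points are involutions. So $g''$ is determined by the parities of the numbers
\[\#\{l:\ t_l=f_i,\ x\gamma_l=x_{m,i}\}\qquad(x\in\co,\ m>n,\ 1\le i\le8).\]
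If $\gamma,\gamma'$ have length at most $r$ and $\gamma\Gamma^0=\gamma'\Gamma^0$, then by (a) the conditions $x\gamma=x_{m,i}$ and $x\gamma'=x_{m,i}$ are equivalent for all $m>n$. So it is enough to know, for each $i$ and each coset $\gamma\Gamma^0$, the parity of the number of $l$ with $t_l=f_i$ and $\gamma_l\in\gamma\Gamma^0$. The map $\gamma\Gamma^0\mapsto\rho\gamma^{-1}$ is four-to-one, and it sends the cosets that occur into the inverted orbit of the word for $\gamma_r$. Hence there are at most $\exp(cr^\nu)2^{32cr^\nu}$ choices for $g''$. This proves \eqref{growth}.

Our requirement on $r_n$ is
\begin{equation}\label{radius}
c_nr_n^{\nu}\le r_n^{0.77}.
\end{equation}
Then $|B(r_n)|\le\exp(r_n^{0.77})$ for every $n$. Since $|B(r)|$ is submultiplicative, $|B(r)|^{1/r}$ tends to its infimum, which is $1$. The growth is superpolynomial because $Y$ contains the Cayley graph of $\Gamma$. This proves (iii).

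\medskip
We now describe the ends of $X$. A {\it cut} is a set $M$ of vertices whose edge boundary $\delta M$ is finite. Every end lies either in $M$ or in its complement. Call two ends {\it $m$-close} if each cut with $|\delta M|\le m$ contains both or neither. This is a $J$-invariant equivalence relation. Ends that can be separated by $k$ vertices are not $16k$-close.

The vertices $\gamma U$, $\gamma\in\Gamma$, span a copy $\Sigma$ of the Cayley graph of $\Gamma$. Since $\Gamma$ normalizes $U$, the translates of $\Sigma$ partition the vertices of $X$, and $U$ fixes $\Sigma$ pointwise. As $\Sigma$ is one-ended it determines an end $\omega$ of $X$, fixed by $\Gamma$ and $U$. If $t$ is one of $s,\tau_1,\tau_2$, then $t$ commutes with the infinite stabilizer of $\rho$ in $\Gamma$. So infinitely many disjoint edges join $\Sigma$ to $t\Sigma$. Hence all of $H$ fixes $\omega$.

For each $n$ there is a decomposition
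\[J=G_1*_{K_1}\cdots*_{K_{n-1}}G_n*_{K_n}J_n,\qquad J_n=\langle H,f_{1,n+1},\dots,f_{8,n+1}\rangle.\]
Let $T_n$ be its Bass--Serre tree and $o$ the vertex with stabilizer $J_n$. Map $X$ to $T_n$ by sending $gU$ to $go$ and edges to geodesics. There are finitely many $J$-orbits of edges in $X$. So the edges whose images contain a given vertex or edge of $T_n$ fall into finitely many orbits under its stabilizer. The groups $G_m$ and $K_m$ have finite orbits in $X$, since $U$ has finite index in them. Thus the two sides of any edge of $T_n$ pull back to complementary cuts, with boundaries of size bounded in terms of $n$. Now $\Sigma$ maps to $o$, and $f_{1,n}o\ne o$ because $f_{1,n}\in G_n\setminus K_n$. Therefore
\begin{equation}\label{distinct}
f_{1,n}\omega\ne\omega\quad\text{for every }n.
\end{equation}

On the other hand,
\begin{equation}\label{close}
\text{if $2^n>m$ and $g\in J_n$, then $g\omega$ is $m$-close to $\omega$.}
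\end{equation}
The elements $g$ for which the conclusion holds form a subgroup containing $H$, so we may assume that $g=f_{i,n+1}$. This commutes with $Q=Q_1\times\dots\times Q_n$, so $Q$ fixes both $\omega$ and $g\omega$. Suppose that these ends are not $m$-close. Among the cuts containing $\omega$ but not $g\omega$, consider those with smallest boundary. They are closed under finite intersections, since
\[|\delta(M\cap M')|+|\delta(M\cup M')|\le|\delta M|+|\delta M'|.\]
So one of them, $M$, is $Q$-invariant. The vertices of $M$ incident with $\delta M$ form a non-empty $Q$-invariant set of size at most $m$. But the action on the coordinate $x$ gives a retraction $J\to\Gamma$ which kills $U$, so $Q$ acts freely on the vertices of $X$. As $|Q|\ge2^n>m$, this is a contradiction.

By \eqref{distinct} and \eqref{close}, $\omega$ and $f_{1,n+1}\omega$ are distinct and $m$-close when $2^n>m$. So $\omega$ is special and $X$ is inaccessible.

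Let $\omega'$ be any thick end, and let $2^n>m$. Direct each edge of $T_n$ towards the side whose preimage contains $\omega'$. An infinite directed ray would give a decreasing sequence of cuts containing $\omega'$, with empty intersection and boundaries of bounded size. This would bound the number of disjoint rays in $\omega'$. Hence there is a vertex $o'$ towards which all incident edges point.

A ray of $\omega'$ cannot eventually map into one component of $T_n\setminus\{o'\}$. So infinitely many of its edges have images containing $o'$. The stabilizer of $o'$ thus has an infinite orbit in $X$, and $o'$ is a translate of $o$. After translating $\omega'$ we may take $o'=o$. The ray then has infinitely many vertices within a bounded distance of the set $J_n/U$.

Let $M$ be a cut containing $\omega'$, with $|\delta M|\le m$. It contains infinitely many vertices of $J_n/U$. This set is a disjoint union of translates $g\Sigma$ with $g\in J_n$, only finitely many of which meet $\delta M$. So one of them has infinitely many vertices in $M$, and then $M$ contains $g\omega$. By \eqref{close}, $M$ contains both $\omega$ and $f_{1,n+1}\omega$. Thus $\omega'$ is $m$-close to both these ends, and it differs from at least one. Since $m$ was arbitrary, $\omega'$ is special. This proves (ii).

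\medskip
It remains to choose the function $R$. We first show that there is a function $N$ with the following property. In a Cayley graph of degree at most $m$, if $2\le k\le m$, then every $k$-contractible closed path of length at most $m$ is $k$-contractible in the ball of radius $N(m)$ about its initial vertex.

Name the generators and their inverses by letters from a fixed alphabet of size $m$. Let $\mathcal R$ be the set of words of length at most $k$ that are trivial in the group. A closed path is $k$-contractible exactly when its label can be reduced to the empty word by inserting and deleting members of $\mathcal R$. For given $m$ there are only finitely many possible pairs consisting of a label and a set $\mathcal R$. Fix a reduction for each pair that has one, and let $N(m)$ be the greatest length of a word occurring in these reductions. A reduction is valid in every group with the same set $\mathcal R$, so $N$ has the stated property. Put
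\[R(L,\ell)=LN(L\ell)+\ell+(L+1)^2.\]

Suppose that $Z$ is an $L$-retract of a Cayley graph of degree at most $L$, by maps $\mu$ and $\mu'$. Extend both maps so that edges go to paths of length at most $L$. Let $4\le k\le\ell$, and let $\pi$ be a $k$-contractible closed path in $Z$ of length at most $\ell$, based at $v$. Then $\mu\pi$ is $Lk$-contractible and has length at most $L\ell$. So it is $Lk$-contractible in the ball of radius $N(L\ell)$ about $\mu v$. Hence $\mu'\mu\pi$ is $L^2k$-contractible in the ball of radius $LN(L\ell)+2L$ about $v$.

Join each vertex of $\pi$ to its image under $\mu'\mu$ by a path of length at most $L$. This gives a free homotopy from $\pi$ to $\mu'\mu\pi$ across closed paths of length at most $(L+1)^2\le L^2k$, each of which meets $\pi$. So $\pi$ is $L^2k$-contractible in the ball of radius $R(L,\ell)$ about $v$.

Carry out the construction with this function $R$. If $X$ or $Y$ were a quasi-retract of a Cayley graph, then for some $n$ it would be an $n$-retract of a Cayley graph of degree at most $n$. Apply the preceding argument, with $L=n$, to the path in \eqref{cycle} or to its image in $Y$. In either case that image is $n^2k$-contractible in the ball of radius $R(n,\ell)$, contrary to \eqref{cycle}. This proves (i), and completes the proof of the Theorem.

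\medskip
Finally we prove the Corollary. Write $S=\{t_1,\dots,t_{15}\}$ and put $m=2^{17}$. In $G\wr\Z/m$ let $a$ be the cyclic shift. Let $t\in G^m$ be the involution with entry $t_i$ at coordinate $2^i$, for $1\le i\le15$, and $1$ elsewhere. Put $\hat G=\langle U^m,a,t\rangle$, and let $\hat Y$ be the graph on $\hat G/U^m$ defined by the generators $a$ and $t$. The shift normalizes $U^m$, and $U^mtU^m$ consists of two cosets. So $\hat Y$ is vertex transitive of degree $4$.

The differences $2^i-2^{i'}$, $i\ne i'$, are distinct modulo $m$. Hence the two shifts of $t$ with $t_i$ and $t_{i'}$ at coordinate $0$ have no other coordinate in the support of both. Their commutator is $[t_i,t_{i'}]$, placed at coordinate $0$. Since $\hat G\cap G^m$ projects onto $G$ at this coordinate, $\hat G$ contains $G_0^m$, where $G_0$ is the normal closure in $G$ of $U$ and all the $[t_i,t_{i'}]$. The group $G/G_0$ is finite, so $\hat G$ has finite index in $G\wr\Z/m$. Thus $\hat G$ acts with finitely many orbits on both $\hat Y$ and the Cartesian power $Y^m$, with vertex stabilizers commensurable with $U^m$. The two graphs are therefore quasi-isometric.

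It follows that $\hat Y$ has intermediate growth and has $Y$ as a quasi-retract. By (i) it is not quasi-isometric to a Cayley graph. Taking the Cartesian product with a single edge raises the degree by one and preserves the quasi-isometry class. This deals with all $d\ge4$.

The case $d\le2$ is trivial, and the case $d=3$ follows from two known results. Let $\Lambda$ be the automorphism group of a cubic vertex transitive graph of subexponential growth. M\"oller \cite{M} showed that the scale of $g\in\Lambda$ is $\lim_n|\Lambda_v(g^{-n}v)|^{1/n}$, for any vertex $v$. The orbit in this formula lies in a ball of radius linear in $n$, so every element has scale $1$. \'Arnad\'ottir, Lederle and M\"oller \cite{ALM} showed that a compactly generated, totally disconnected, locally compact group with a cubic Cayley--Abels graph, in which every element has scale $1$, has a compact open normal subgroup. The quotient of $\Lambda$ by such a subgroup is finitely generated, and its Cayley graph is quasi-isometric to the given graph. The Corollary follows.

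\end{document}
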